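\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}[section]
\newcommand{\qed}{\hfill$\Box$}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{The Approximability of Minimum Cost and Minimum\\ Congestion Single-Sink Unsplittable Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the single-sink unsplittable flow problem, each demand must travel to a common sink along one path.
Dinitz, Garg and Goemans showed that any fractional flow can be made unsplittable while adding at most
$d_{max}$, the largest demand, to the load of each arc. Goemans conjectured that this can be done without
raising the cost. The conjecture was refuted in 2026, but the counterexample leaves open whether it is true
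up to constants. To our knowledge, no overload bound of $O(d_{max})$ was known with {\em any} constant
factor in the cost.

We prove that the conjecture is true up to constants, and that the constant in the cost can be taken
arbitrarily close to one. For every $\eps>0$, any fractional flow can be made unsplittable with overload
$O(\log\frac2\eps)\cdot d_{max}$ and at most $1+\eps$ times the cost. The bound is independent of the
network, of the number of demands and of the size of the flow. The algorithm is randomized, and its guarantee
holds in expectation on every arc separately.

We also settle the approximability of minimum congestion under the no-bottleneck assumption. The known
hardness factor was $\frac32$. We raise it to $2-\eps$, which matches the algorithm of Dinitz et al.
\end{abstract}

\section{Introduction}

This paper studies how much capacity and cost must be added to a single-sink flow to make it unsplittable.
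The input is a directed graph $G=(V,E)$, a sink $t$, and a set $I$ of demands. Demand $i$ has a source
$s_i\ne t$ and a size $d_i>0$. A {\em flow for $I$} is a vector $f\in\mathbb{R}_{\ge0}^E$ whose net outflow at each
node $v\neq t$ is the total size of the demands located at $v$. It is {\em unsplittable} if it equals
$\sum_i d_i\chi(P_i)$, where $P_i$ is a path from $s_i$ to $t$ and $\chi(P_i)$ is its incidence vector.
Given arc capacities $u_e$, there are three natural objectives.
\begin{itemize}
\item {\tt Congestion}: Route every demand, minimizing the factor $\alpha\ge1$ by which the capacities must be scaled.
\item {\tt Cost}: Route every demand, minimizing $c\cdot y$, where $y$ is the flow and $c\ge0$ gives the cost per unit on each arc.
\item {\tt Profit}: Route a most profitable subset of the demands within the capacities.
\end{itemize}
The {\em no-bottleneck assumption} is the condition $d_{max}\le u_{min}$. Shepherd and Vetta~\cite{SV} showed
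that without it the profit problem is polynomially hard to approximate, even when all demands and capacities
are nearly equal. In that regime, good solutions can be found only if some overload is tolerated. We ask how
much overload is needed, and what else can be guaranteed at the same time.

\subsection{Previous Work}

The central result on this question is due to Dinitz, Garg and Goemans. They state it for a single source,
which is equivalent after reversing all arcs.

\begin{thm}[\cite{DGG}]\label{thm:dgg}
Given a flow $f$ for $I$, one can find in polynomial time an unsplittable flow $y$ for $I$ that uses only arcs
with $f_e>0$ and satisfies $y_e\le f_e+d_{max}$ on every arc.
\end{thm}

This theorem says nothing about cost. An expensive arc that carries a tiny fraction of a demand in $f$ may
carry a whole demand in $y$. Goemans conjectured that one can also require $c\cdot y\le c\cdot f$; see~\cite{Sk}.
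That would have generalized to networks the rounding theorem of Shmoys and Tardos~\cite{ST}, for jobs whose
sizes do not depend on the machine. In 2026, Rybin found a counterexample; see the accounts in~\cite{BLRT,GXLL}.

Positive results have needed either special structure or an overload that grows with the instance.
Skutella~\cite{Sk}, building on Kolliopoulos and Stein~\cite{KS}, proved the conjecture when the demand sizes
divide one another. For general sizes he obtained $y\le 2f+d_{max}$ at no extra cost. A finer grouping of the
sizes turns this into $(1+\eps)f+O(d_{max}/\eps)$, but the overload on a heavily used arc can still be
arbitrarily many times $d_{max}$. Overload $O(d_{max})$ at no extra cost is known for planar graphs~\cite{TVZ}
and for series-parallel graphs~\cite{MSW}. Swamy et al.~\cite{STVZ} showed that it would follow in general from
the two-sided conjecture of Morell and Skutella~\cite{MS}. For general graphs, we know of no unconditional
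result that combines overload $O(d_{max})$ with cost $O(c\cdot f)$.

Under the no-bottleneck assumption, Theorem~\ref{thm:dgg} gives a $2$-approximation for congestion. The best
lower bound we are aware of is $\frac32$, inherited from machine scheduling~\cite{LST}. Erlebach and
Hall~\cite{EH} ruled out congestion $2-\eps$ for algorithms that must also achieve the optimal cost.

\subsection{Our Results}

Our main theorem restores Goemans' conjecture up to a constant in the overload and a factor $1+\eps$ in the cost.

\begin{thm}\label{thm:main}
Let $f$ be a flow for $I$ and let $0<\eps\le1$. In time polynomial in the input size and $\log\frac1\eps$, one can
sample an unsplittable flow $y$ for $I$ such that, on every arc $e$,
$$y_e\le f_e+\Big(45\ln\frac4\eps+20\Big)d_{max}\ \text{ always},\qquad\text{and}\qquad \E[y_e]\le(1+\eps)f_e .$$
\end{thm}

The algorithm does not look at the costs, so $\E[c\cdot y]\le(1+\eps)\,c\cdot f$ for all $c\ge0$ at once. In
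particular, for each $c$ some outcome satisfies both the load bound and the cost bound. To find one, run the
algorithm with $\eps/2$ and repeat it. By Markov's inequality, each run has cost at most $(1+\eps)\,c\cdot f$
with probability at least $\eps/4$.

If a larger factor in the cost is acceptable, the overload can be made quite small.

\begin{thm}\label{thm:const}
Given a flow $f$ for $I$, one can sample in polynomial time an unsplittable flow $y$ for $I$ with
$y\le f+\frac72d_{max}$ always and $\E[y]\le5f$.
\end{thm}

Our method charges each arc only for the demand sizes that actually use it. It therefore applies
{\bf without} the no-bottleneck assumption.

\begin{cor}\label{cor:nonba}
Suppose an instance with arbitrary capacities has a feasible unsplittable flow of cost $C$. In expected time
polynomial in the input size and $1/\eps$, one can find an unsplittable flow $y$ of cost at most $(1+\eps)C$ with
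$y_e\le u_e+O(\log\frac2\eps)\cdot\min\{u_e,d_{max}\}$ on every arc.
\end{cor}

The method also helps when no overload is allowed. Let $\beta=d_{max}/u_{min}$ be the bottleneck value. For the
profit objective, the usual grouping argument (see~\cite{CMS}) loses a fraction of order $\sqrt\beta$. We make the
loss almost linear in $\beta$.

\begin{cor}\label{cor:profit}
For $\beta\le1$, the profit problem has a randomized polynomial time algorithm whose expected profit is at least
$1-O(\beta\log\frac2\beta)$ times the fractional optimum.
\end{cor}

Finally, we show that no efficient algorithm can bring the overload below $d_{max}$. This holds even when there
are no costs and a routing with no overload exists.

\begin{thm}\label{thm:hard}
For any $\eps>0$, it is NP-hard to distinguish instances that can be routed unsplittably with congestion $1$
from instances that need congestion at least $2-\eps$. This holds in acyclic networks with unit capacities,
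$d_{max}=1$, and only two demand sizes.
\end{thm}

Thus the approximation threshold for congestion under the no-bottleneck assumption is exactly $2$, unless $P=NP$.
We stress that we do not obtain the case $\eps=0$ of Theorem~\ref{thm:main}. Whether overload $O(d_{max})$ is
possible at {\em no} extra cost remains open.

\subsection{Overview of Paper}

Section~\ref{sec:offset} presents our basic tool, which rounds a flow to a shifted lattice.
In Section~\ref{sec:const} we use it to remove the thin arcs on which Theorem~\ref{thm:dgg} loses control of the
cost. This proves Theorem~\ref{thm:const}. In Section~\ref{sec:main} we show how to route a constant fraction of
the flow at no extra expected cost, and deduce Theorem~\ref{thm:main} and its corollaries.
Section~\ref{sec:hard} proves Theorem~\ref{thm:hard}.

\section{Rounding a Flow with an Offset}\label{sec:offset}

We may assume that the support of $f$ is acyclic, since cancelling cycles only lowers $f$. Then $f$ is a sum of
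flows $f_i$, one for each demand. If all demands have size $\delta$ and all values of $f$ are multiples of $\delta$,
then $f$ decomposes into one path per demand. Our algorithms also apply to undirected graphs, after orienting
each edge in the direction of its flow.

The next lemma is the standard randomized form of flow integrality, applied to a difference $z-o$. We call $o$
the {\em offset}. When no offset is mentioned, it is zero.

\begin{lemma}\label{lem:round}
Let $z$ and $o$ be real vectors on the arcs of a directed graph, and let $\gamma>0$. Suppose that the net outflow
of $z-o$ at every node is a multiple of $\gamma$. Then one can sample in polynomial time a vector $z'$ such that:\\
(i) $z'$ has the same net outflows as $z$, and $\E[z']=z$.\\
(ii) On each arc, $z'_e-o_e$ is $z_e-o_e$ rounded up or down to a multiple of $\gamma$.
\end{lemma}
\noindent{\bf Proof.}
Call an arc {\em loose} if $z_e-o_e$ is not a multiple of $\gamma$. No node meets exactly one loose arc. So, if any
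loose arcs exist, they contain a cycle of the underlying undirected graph. Let $\lambda_1,\lambda_2>0$ be the
amounts that can be pushed around this cycle, in its two directions, until some arc stops being loose. Push
$\lambda_1$ in the first direction with probability $\lambda_2/(\lambda_1+\lambda_2)$, and otherwise push $\lambda_2$
in the second. This preserves net outflows and expectations, and reduces the number of loose arcs. Repeat until
none remain. \qed

\medskip
We will use two consequences of (ii). First, $|z'_e-z_e|<\gamma$ on every arc. Second, if $o_e=0$ and $z_e\ge0$, then
$z'_e$ is a non-negative multiple of $\gamma$, and it is zero whenever $z_e$ is.

The offset is what lets us handle arbitrary sizes. These need not be multiples of any useful $\gamma$. However,
if $o$ is {\em any} flow for the same demands as $z$, then $z-o$ is a circulation, and the lemma applies for
every $\gamma$.

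\section{Constant Overload at Constant Cost}\label{sec:const}

Suppose that every arc used by $f$ carried at least $d_{max}/4$. Then Theorem~\ref{thm:dgg} would give $y\le5f$,
and the cost would take care of itself. We arrange this in two roundings. The first gives each demand a path
carrying a large share of it. The second uses these paths as the offset.

\begin{lemma}\label{lem:finish}
Let $f$ be a flow with acyclic support for demands whose sizes lie in $(\delta,2\delta]$. One can sample in polynomial
time an unsplittable flow $y$ for these demands, inside the support of $f$, with $y\le f+\frac72\delta$ and $\E[y]\le5f$.
\end{lemma}
\noindent{\bf Proof.}
Let $g=\sum_i\frac{\delta}{d_i}f_i$. This flow sends $\delta$ units for each demand, and $g\le f$. Apply
Lemma~\ref{lem:round} to $g$ with $\gamma=\delta$. The result can be written as $g'=\delta\sum_i\chi(P_i)$, where $P_i$
runs from $s_i$ to $t$. Put
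$$z=(f-g)+g'\qquad\text{and}\qquad o=\sum_i d_i\chi(P_i).$$
Both are flows for the given demands. So we may apply Lemma~\ref{lem:round} to $z$ with offset $o$ and
$\gamma=\delta/2$. Let $z'$ be the result.

If $e$ lies on some $P_i$, then $z_e\ge\delta$, and so $z'_e>\delta/2$. If it does not, then $o_e=0$, and so $z'_e$ is a
non-negative multiple of $\delta/2$. Hence $z'$ is a flow in which every arc carries either nothing or at least
$\delta/2$. It vanishes wherever $f$ does, and it satisfies $\E[z']=f$ and $z'\le f+\frac32\delta$.

Apply Theorem~\ref{thm:dgg} to $z'$. The resulting flow $y$ is zero where $z'_e=0$. Elsewhere,
$y_e\le z'_e+2\delta\le5z'_e$. Both bounds follow. \qed

\medskip
As in~\cite{KS}, we now treat each range of sizes separately.

\medskip
\noindent{\bf Theorem~\ref{thm:const}.} {\itshape
Given a flow $f$ for $I$, one can sample in polynomial time an unsplittable flow $y$ for $I$ with
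$y\le f+\frac72d_{max}$ always and $\E[y]\le5f$.}

\medskip
\noindent{\bf Proof.}
For $j\ge1$ let $\delta_j=2^{-j}d_{max}$, and let group $j$ consist of the demands with sizes in $(\delta_j,2\delta_j]$.
Apply Lemma~\ref{lem:finish} to the sum of the flows $f_i$ in each non-empty group, and add the results. The
overload is at most $\frac72\sum_j\delta_j=\frac72d_{max}$. \qed

\section{Constant Overload at Cost $1+\eps$}\label{sec:main}

We follow a two-step plan.

(1) We route some of the demands unsplittably and adjust the flow of the others. This preserves the expected
load of every arc exactly, and shrinks the expected fractional part by a constant factor.

(2) After $O(\log\frac2\eps)$ such rounds, the expected fractional part is at most $\frac\eps4f$. We can then afford to
finish with Lemma~\ref{lem:finish}.

The repeated partial rounding in (1) is in the spirit of Beck's partial colouring method~\cite{Beck}, although
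our rounding step uses only flow integrality.

\subsection{Routing a Constant Fraction of the Flow}

\begin{lemma}\label{lem:peel}
Let $f$ be a flow with acyclic support for a set $J$ of demands whose sizes lie in $(\delta,\frac43\delta]$. One can sample in
polynomial time a set $S\subseteq J$, an unsplittable flow $y$ for $S$, and a flow $r$ for $J\setminus S$, both inside the
support of $f$, such that
$$y+r\le f+3\delta,\qquad \E[y+r]=f,\qquad \E[r]\le\tfrac{13}{16}f.$$
\end{lemma}

Scale so that $\delta=1$, and delete the arcs outside the support of $f$. Think of demand $i$ as one unit plus an
{\em excess} $d_i-1\le\frac13$. The units are easy to route. The difficulty is that each excess must follow its unit,
and many excesses may pile up on one arc. We therefore make the units travel in pairs. Once a pair has met, one
member can carry its excess by borrowing room from the other.

\subsubsection{Pairing the Units}

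Let $g=\sum_i f_i/d_i$ and $h=f-g$. Thus $g$ carries the units, $h\ge0$ carries the excesses, and $g\ge\frac34f$.
Apply Lemma~\ref{lem:round} to $g$ with $\gamma=1$. This gives an integral flow $g'=\sum_i\chi(P_i)$, where $P_i$ runs from
$s_i$ to $t$.

Scan the nodes other than $t$ in topological order. At node $v$, as long as two unpaired demands have paths
containing $v$, pair them and call $v$ their {\em gate}. Demands that are never paired have gate $t$. Let $v_i$ be
the gate of $i$, and let $A_i$ be the part of $P_i$ from $s_i$ to $v_i$.

\begin{claim}\label{cl:disjoint}
The paths $A_i$ are arc-disjoint.
\end{claim}
\noindent{\bf Proof.}
If an arc leaving $v$ lies on $A_i$, then $P_i$ contains $v$ and $i$ is still unpaired after $v$ is scanned. At most one
demand has this property. \qed

\medskip
Let $b=g'-\sum_i\chi(A_i)$ be the flow beyond the gates. Its net outflow at every node is even, so we may apply
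Lemma~\ref{lem:round} to it with $\gamma=2$. Call the result $b'$. Since $b$ is integral, $b'\le b+1$. The integral flow
$b'/2$ decomposes into one path for each pair, running from its gate to $t$. Let $Q_i$ be the path of the pair
containing $i$, or the trivial path at $t$ if $i$ is unpaired. Then $b'=\sum_i\chi(Q_i)$. Write $n_e=b'_e/2$ for the
number of pairs using arc $e$.

\subsubsection{Attaching the Excesses}

Form an auxiliary network by adding, for each demand $i$, a new source $i^*$ of size $d_i$ with two outgoing arcs.
The {\em main link} goes to $v_i$ and stands for the path $A_i$. The {\em side link} goes to $s_i$. Define two vectors
on this network as follows.
\begin{center}
\begin{tabular}{|c|ccc|}
\hline
 & main link of $i$ & side link of $i$ & arcs of $G$\\
\hline
$z$ & $1$ & $d_i-1$ & $b'+h$\\
$o$ & $d_i$ & $0$ & $\sum_i d_i\chi(Q_i)$\\
\hline
\end{tabular}
\end{center}
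Both send $d_i$ from each $i^*$ to $t$. Apply Lemma~\ref{lem:round} to $z$ with offset $o$ and $\gamma=\frac23$, obtaining
$z'$. Let $a_i$ be the value of $z'$ on the side link of $i$. The main link then carries $d_i-a_i$.

\begin{claim}\label{cl:room}
Condition on the paths $A_i$ and $Q_i$. Then:\\
(i) $a_i\in\{0,\frac23\}$, and $a_i=0$ with probability at least $\frac12$.\\
(ii) $z'_e\ge\frac43n_e$ on every arc $e$ of $G$.
\end{claim}
\noindent{\bf Proof.}
On a side link the offset is zero and $z$ is at most $\frac13$. So $a_i\in\{0,\frac23\}$ and $\E[a_i]\le\frac13$, which gives (i).
If $n_e=0$, then $o_e=0$ and $z_e\ge0$, so $z'_e\ge0$. If $n_e\ge1$, then
$z'_e>z_e-\frac23\ge2n_e-\frac23\ge\frac43n_e$. \qed

\medskip
We return to $G$ by replacing each main link with its path. Writing $z_G$ and $z'_G$ for the restrictions to the arcs of $G$, put
$$f'=z'_G+\sum_i(d_i-a_i)\chi(A_i).$$
By Claim~\ref{cl:room}, $f'\ge0$. It is a flow for $J$: demand $i$ sends $d_i-a_i$ along $A_i$ and joins $z'_G$ at $v_i$,
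while its remaining $a_i$ joins $z'_G$ at $s_i$.

\subsubsection{Selecting the Demands}

\noindent{\bf Proof of Lemma~\ref{lem:peel}.}
From each pair choose one member uniformly at random, independently of everything else. Choose every unpaired
demand as well. Let $S$ be the set of chosen demands $i$ with $a_i=0$. Route each $i\in S$ along $A_i$ and then $Q_i$.
This is a path, since the graph is acyclic. Let $y$ be the resulting unsplittable flow.

We first check that $y\le f'$. For $i\in S$, the load $d_i\chi(A_i)$ is one of the terms of $f'$. The paths $Q_i$ with
$i\in S$ place a load of at most $\frac43n_e$ on arc $e$, because $S$ contains at most one member of each pair. By
Claim~\ref{cl:room}(ii), this is at most $z'_e$. Hence $r=f'-y$ is a flow for $J\setminus S$.

Next, since $f=g+h$, $z_G=b'+h$ and $g'=b+\sum_i\chi(A_i)$, we have
$$f'-f=(g'-g)+(b'-b)+(z'_G-z_G)+\sum_i(d_i-a_i-1)\chi(A_i).$$
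On any arc the four terms are at most $1$, $1$, $\frac23$ and $\frac13$. The last bound uses Claim~\ref{cl:disjoint}.
Thus $y+r=f'\le f+3$. Each term has mean zero given the preceding roundings; for the last term, this is because
$\E[a_i]=d_i-1$. Thus $\E[y+r]=f$.

Finally, given all the paths $A_i$ and $Q_i$, each demand lies in $S$ with probability at least $\frac14$. As $d_i\ge1$,
$$\E[y]\ \ge\ \tfrac14\,\E\Big[\sum_i\chi(A_i)+b'\Big]\ =\ \tfrac14\,\E[g']\ =\ \tfrac14\,g\ \ge\ \tfrac3{16}f.$$
Therefore $\E[r]=f-\E[y]\le\frac{13}{16}f$. \qed

\subsection{Routing All of the Flow}\label{sec:all}

For $j\ge1$ let $\delta_j=(\frac34)^jd_{max}$, and let group $j$ consist of the demands with sizes in
$(\delta_j,\frac43\delta_j]$. Note that $\sum_j\delta_j=3d_{max}$. Let $f^j$ be the sum of the flows $f_i$ in group $j$.

Apply Lemma~\ref{lem:peel} to $f^j$, then to the flow $r$ that it leaves, and so on for $R$ rounds. Let $Y^j$ be the
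sum of the unsplittable flows produced, and let $r^j$ be the final remainder. Both lie in the support of $f^j$.
Induction on the rounds gives
\begin{equation}\label{eq:rounds}
Y^j+r^j\le f^j+3R\,\delta_j,\qquad \E[Y^j+r^j]=f^j,\qquad \E[r^j]\le\big(\tfrac{13}{16}\big)^Rf^j\le e^{-R/5}f^j .
\end{equation}
After each round, every flow value is an integer combination of $\frac23\delta_j$ and the sizes $d_i$. So the numbers
involved keep polynomial length.

\medskip
\noindent{\bf Theorem~\ref{thm:main}.} {\itshape
Let $f$ be a flow for $I$ and let $0<\eps\le1$. In time polynomial in the input size and $\log\frac1\eps$, one can
sample an unsplittable flow $y$ for $I$ with $y\le f+(45\ln\frac4\eps+20)d_{max}$ always and $\E[y]\le(1+\eps)f$.}

\medskip
\noindent{\bf Proof.}
Take $R=\lceil5\ln\frac4\eps\rceil$. In each non-empty group, apply Lemma~\ref{lem:finish} to $r^j$ and add the result to
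$Y^j$. This gives an unsplittable flow $y^j$ for the whole group, inside the support of $f^j$. By (\ref{eq:rounds}),
\begin{equation}\label{eq:group}
y^j\le f^j+\big(3R+\tfrac72\big)\delta_j,\qquad
\E[y^j]\le\E[Y^j]+5\,\E[r^j]=f^j+4\,\E[r^j]\le(1+\eps)f^j .
\end{equation}
Let $y=\sum_jy^j$. Its overload is at most $(9R+\frac{21}2)d_{max}\le(45\ln\frac4\eps+20)d_{max}$. \qed

\subsection{Bottlenecks and Profits}

\noindent{\bf Proof of Corollary~\ref{cor:nonba}.}
By linear programming, find cheapest flows $f_i$ whose sum respects the capacities and in which demand $i$ avoids
every arc with $u_e<d_i$. The feasible unsplittable flow satisfies these constraints, so the cost is at most $C$.
Form the flows $f^j$, cancel cycles within each, and proceed as above with $\eps/2$.

Group $j$ can use arc $e$ only if $\delta_j<u_e$. These values $\delta_j$ sum to at most $\min\{4u_e,3d_{max}\}$. The load
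bound therefore follows from (\ref{eq:group}). Repeat the algorithm until the cost is at most $1+\eps$ times that of
the linear program. This takes $O(1/\eps)$ runs in expectation. \qed

\medskip
\noindent{\bf Proof of Corollary~\ref{cor:profit}.}
Take an optimal fractional solution with acyclic support, and let $x_i$ be the fraction of demand $i$ that it routes.
Put $R=\lceil5\ln\frac2\beta\rceil$ and $\lambda=1-9R\beta$. We may assume $\lambda>0$, as otherwise the claim is vacuous.

Scale the solution by $\lambda$. Move each demand $i$ to a new node with two outgoing arcs. An {\em accepting} arc to
$s_i$ carries $\lambda x_id_i$, and an arc straight to $t$ carries the rest. Run $R$ rounds in each group, and keep the
demands that $\sum_jY^j$ routes through their accepting arcs.

By (\ref{eq:rounds}), the load on an original arc is at most $\lambda u_e+9Rd_{max}\le u_e$. Also by (\ref{eq:rounds}),
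$\E[Y^j]\ge(1-\beta)f^j$. Applied to the accepting arc of $i$, this shows that $i$ is kept with probability at least
$(1-\beta)\lambda x_i$. \qed

\section{Tight Hardness of Congestion with the\\ No-Bottleneck Assumption}\label{sec:hard}

Fix an integer $W\ge2$ with $1/W\le\eps$. The reduction again has two steps. We first obtain a hard selection problem,
using the Ramsey argument that Chekuri and Khanna~\cite{CK} applied to packing programs. We then build a network in
which large demands make the selection and small demands test it.

\subsection{A Selection Problem}

For every $\eta>0$, it is NP-hard to distinguish $N$-vertex graphs with a clique of size at least $N^{1-\eta}$
(YES-instances) from those with no clique larger than $N^\eta$ (NO-instances)~\cite{Ha,Zu}. Take $\eta=1/(2W)$, and let
$X$ be such a graph, with $N$ large.

There are $\tau=\lceil N^{1-\eta}\rceil$ {\em slots}. An {\em option} is a pair consisting of a slot and a vertex of $X$. Two
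options {\em clash} if their slots differ and their vertices are equal or non-adjacent. A {\em test} is a set of $W$
pairwise clashing options. There are polynomially many tests. A {\em selection} consists of one option for each slot.

\begin{claim}\label{cl:select}
In a YES-instance, some selection contains at most one option from every test. In a NO-instance, every selection
contains an entire test.
\end{claim}
\noindent{\bf Proof.}
In a YES-instance, assign distinct vertices of a clique to the slots. No two selected options clash.

In a NO-instance, let $s=\lfloor N^\eta\rfloor+1$. Any $s$ selected options include two that clash, since otherwise
their vertices would form a clique of size $s$. The Erd\H{o}s--Szekeres bound on the Ramsey number for $s$ and $W$ is
$\binom{s+W-2}{W-1}\le s^{W-1}$, which is at most $\tau$ for large $N$. So some $W$ selected options pairwise clash. \qed

\subsection{The Network}

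All arcs have capacity $1$. {\em Large} demands have size $1$, and {\em small} demands have size $1/W$.
\begin{itemize}
\item Each slot has a node holding one large demand. For each option of the slot, there is a path from this node to
$t$. These {\em option paths} are internally disjoint.
\item On each option path, one arc is {\em marked} for every test containing the option. Marked arcs are node-disjoint
and avoid the two ends of the path.
\item Each test has a node holding $W(W-1)$ small demands. It has an arc to the tail of each of the test's $W$ marked arcs.
\item Each marked arc has $W$ {\em guard} nodes of its own. A guard holds $W-1$ small demands, has an arc from the head
of the marked arc, and has a single outgoing arc, which goes to $t$.
\end{itemize}
The network is acyclic and has polynomial size.

\medskip
\noindent{\bf Theorem~\ref{thm:hard}.} {\itshape
For any $\eps>0$, it is NP-hard to distinguish instances that can be routed unsplittably with congestion $1$
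from instances that need congestion at least $2-\eps$. This holds in acyclic networks with unit capacities,
$d_{max}=1$, and only two demand sizes.}

\medskip
\noindent{\bf Proof.}
In a YES-instance, route the large demands along the selection given by Claim~\ref{cl:select}. Each test then has at
least $W-1$ unused marked arcs. Send $W$ of its small demands through each of $W-1$ such arcs, and from there send one to
each guard. Every arc has load at most $1$.

Now take any unsplittable routing in a NO-instance. If a large demand visits a guard, the arc from that guard to $t$ has
load at least $2-1/W$. Otherwise every large demand follows one option path, because the only arcs leaving an option
path lead to guards. This defines a selection. By Claim~\ref{cl:select}, there is a test whose $W$ marked arcs all carry
a large demand. The tail of a marked arc has no other outgoing arc, so the small demands of this test must cross these
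$W$ arcs. Their total size is $W-1$. Hence one of the arcs has load at least $1+(W-1)/W\ge2-\eps$. \qed

\section{Conclusion}

The main remaining question is whether the factor $\log\frac2\eps$ in Theorem~\ref{thm:main} is necessary. An instance has only
finitely many unsplittable flows, so a bound independent of $\eps$ would give overload $O(d_{max})$ at no extra cost. We
also do not obtain a lower bound $y\ge f-O(d_{max})$, because the final application of Theorem~\ref{thm:dgg} can remove a
large amount of flow from an arc. Lastly, it would be interesting to extend Theorem~\ref{thm:hard} to undirected graphs.

\end{document}
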